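\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Relative entropy, energy and nuclearity\\ in general quantum field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

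\begin{document}
\maketitle

\begin{abstract}
We prove a Bekenstein bound for arbitrary states of an arbitrary local quantum field theory in at least three space dimensions. The relative entropy of a state with respect to the vacuum, on a double cone of radius $r$, is at most $Cr$ times its energy, where $C$ depends only on the dimension. The state need not be localized, and neither Lorentz symmetry nor a phase space condition is assumed. Conversely, the least energy needed to prepare a state in a double cone is bounded by its relative entropy in a larger one. As consequences we obtain a strong data processing inequality for nested double cones and a H\"older estimate for the separating property of the vacuum. We also prove a converse to the theorem of Buchholz and Wichmann: the split property implies energy nuclearity at low temperatures. The proofs use hockeystick divergences and the logarithms of smeared Neyman--Pearson tests.
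\end{abstract}

\section{Introduction and overview}

\paragraph{Distinguishing states in quantum field theory.}
The observables of a bounded spacetime region form a von Neumann algebra, usually of type III \cite{haag}. How well they distinguish a state $\varphi$ from the vacuum $\omega$ is measured by the hockeystick divergences
\begin{equation}
E_t(\varphi|\omega)=\|(\varphi-t\omega)_+\|=\max_p\,[\varphi(p)-t\,\omega(p)],
\end{equation}
where $p$ runs over the projections of the algebra. Correa da Silva, Fr\"ob, Lechner and Sangaletti \cite{cfls}, extending a formula of Frenkel \cite{frenkel}, showed that on every von Neumann algebra Araki's relative entropy is
\begin{equation}
S(\varphi|\omega)=\int_1^\infty\Bigl[\frac1t E_t(\varphi|\omega)+\frac1{t^2}E_t(\omega|\varphi)\Bigr]\dd t .
\end{equation}
They name quantum field theory as their motivation. There the formula raises a basic question: how large are these quantities for states of finite energy, and is $S(\varphi|\omega)$ finite at all?

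\paragraph{Entropy and energy.}
Bekenstein proposed that the entropy of a system is bounded by its size times its energy \cite{bekenstein}, and Casini related this to the positivity of relative entropy \cite{casini}. Longo \cite{longo} proved the upper bound $S(\varphi|\omega)\le2\pi r\,\varphi(H)$ for a region of width $2r$ and vector states which are \emph{localized} in it, that is, which agree with the vacuum outside. Hollands and Longo \cite{hollandslongo} treated approximately localized and charged states, at the price of an additive term that measures the failure of localization. These results do not cover a general state of finite energy. For wedges, the derivative of the relative entropy in a null direction is given by a minimal null energy. This was conjectured by Wall \cite{wall} and proven by Ceyhan and Faulkner \cite{ceyhanfaulkner,faulkner}. It controls differences of relative entropies of unbounded regions, and it relies on the geometric action of their modular groups, which is not available for double cones.

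\paragraph{Nuclearity and the split property.}
A related question concerns the number of local degrees of freedom. Let $\A_r$ be the algebra of a double cone of radius $r$. Buchholz and Wichmann found that nuclearity of the maps
\begin{equation}\label{eq:Theta}
\Theta_{\beta,r}\colon\A_r\to\Hil,\qquad x\mapsto e^{-\beta H}x\Omega,
\end{equation}
with suitable bounds, implies the statistical independence of separated regions, known as the split property \cite{bw,bdf}. In the opposite direction, the split property is known to imply compactness of these maps \cite{bdl}. For diffeomorphism covariant nets on the circle, Henriques and Tener recently proved the trace class condition, and hence nuclearity, by conformal methods \cite{ht}. We know of no earlier derivation of nuclearity from the split property alone.

\paragraph{Aims and overview of the article, connection to the literature.}
We work with a local, translation covariant net satisfying the spectrum condition in $s\ge3$ space dimensions, and write $S_r$ for the relative entropy on $\A_r$. Our main result, Thm.~\ref{thm:main}, is that \emph{every} normal state in the vacuum representation satisfies
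\begin{equation}\label{eq:intromain}
S_r(\varphi|\omega)\le C_s\,r\,\varphi(H).
\end{equation}
The constant depends only on $s$, and $C_3<1100$. In particular it does not depend on the masses, the interaction or the number of species. The bound also holds in any other positive energy representation, with $\omega$ replaced by the limit of $\varphi$ at spatial infinity, whose existence is part of the result. It is false for $s=2$.

In Sec.~\ref{sec:decay} we deduce the estimate $\|xe^{-rH}\|\le C\|x\Omega\|^{\gamma}\|x\|^{1-\gamma}$ for $x\in\A_r$, which gives power law decay of hockeystick divergences. In Sec.~\ref{sec:converse} we compare relative entropy with the least energy $W_r(\varphi)$ needed to prepare $\varphi$ on $\A_r$, and find
\begin{equation}\label{eq:introtwo}
\frac{S_r(\varphi|\omega)}{C_s\,r}\le W_r(\varphi)\le\frac{S_R(\varphi|\omega)}{\pi(R-r)},\qquad r<R .
\end{equation}
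Thus, up to constants and a change of radius, local relative entropy is radius times energy.

Sec.~\ref{sec:split} is about \eqref{eq:Theta}. Thm.~\ref{thm:split} shows that the split property at distances proportional to $r$ is equivalent to nuclearity at inverse temperatures proportional to $r$.

Two questions remain open. We do not know the best constant in \eqref{eq:intromain}, and for localized states the constant of \cite{longo} is much smaller than ours. We also do not know whether the split property at all distances implies nuclearity at all temperatures.

\paragraph{Proving the energy bound.}
No modular group is computed. By passing to many copies of the theory, we may assume that there is a local projection $p$ with $\varphi(p)\approx1$ and $\omega(p)\le e^{-\Lambda}$, where $\Lambda$ is close to the relative entropy. We smear $p$ with a kernel whose logarithm has slope of order $\Lambda/r$, and let $x$ be the logarithm of the result. The function $f(\ba)=\varphi(\alpha_\ba x)$ then drops by about $\Lambda$ between the origin and spatial infinity. For $s\ge3$ this forces $\int|\nabla f|^2\gtrsim\Lambda^2r^{s-2}$.

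On the other hand, locality and positivity of the energy bound this integral by $r^s\varphi(H)$ times a double commutator $\|[x,[x,P]]\|$ with the translation generators. Both $x$ and $[x,P]$ are of order $\Lambda$, but because $x$ is a logarithm, their commutator is only of order $\Lambda$ and not $\Lambda^2$. Comparing the two bounds gives $\Lambda\lesssim r\varphi(H)$. This is carried out in Secs.~\ref{sec:tests} and~\ref{sec:bound}. Three analytic lemmas are postponed to Sec.~\ref{sec:lemmas}.

\paragraph{Notation.}
For $a=(a^0,\ba)\in\R^{1+s}$ we put $|a|_1=|a^0|+|\ba|$ and $\OO_r=\{a:|a|_1<r\}$, and we identify $\ba$ with $(0,\ba)$. The area of the unit sphere in $\R^s$ is $|\mathbb S^{s-1}|$. Scalar products are linear in the second entry, and tensor products of von Neumann algebras are von Neumann tensor products. We write $\mathbf 1[h>u]$ for the spectral projection of $h$ for the interval $(u,\infty)$.

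We use the \emph{two-constants theorem} \cite{ransford} in the following form. Let a holomorphic function be bounded by $u$ on a plane domain, and by $v\le u$ on a part of the boundary that has harmonic measure at least $\theta$ at the point $z$. Then its value at $z$ is bounded by $u^{1-\theta}v^\theta$.

\section{Hypothesis tests in local algebras}\label{sec:tests}

\subsection{Many copies}

The next lemma is a form of the quantum Stein lemma \cite{jops}, and its second part uses the smoothing argument of \cite{dattarenner}. We derive it from the modular bounds on hockeystick divergences.

\begin{lemma}\label{lem:stein}
Let $\varphi,\psi$ be normal states on a von Neumann algebra $\M$, and let $\lambda>0$.
\begin{enumerate}
\item If $\lambda<S(\varphi|\psi)$, there are projections $p_n\in\M^{\otimes n}$ with $\varphi^{\otimes n}(p_n)\to1$ and $\psi^{\otimes n}(p_n)\le e^{-n\lambda}$.
\item If $\lambda>S(\varphi|\psi)$, there are normal states $\varphi_n$ on $\M^{\otimes n}$ with $\|\varphi_n-\varphi^{\otimes n}\|\to0$ and $\varphi_n\le2e^{n\lambda}\psi^{\otimes n}$ for large $n$.
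\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu$ be the spectral measure of the relative modular operator $\Delta_{\psi,\varphi}$ in the vector representing $\varphi$. Then $\int u\dd\mu\le1$ and $S(\varphi|\psi)=-\int\ln u\dd\mu$. By \cite[Prop.~3.8]{cfls}, which builds on \cite{jops,ogata}, we have for $t>0$ and $0<\theta\le1$
\begin{equation}
1-t^\theta\Bigl(\int u^\theta\dd\mu\Bigr)^n\le E_t(\varphi^{\otimes n}|\psi^{\otimes n})\le\int\frac{\mathrm d\mu(u_1)\cdots\mathrm d\mu(u_n)}{1+t\,u_1\cdots u_n}.
\end{equation}
Take $t=e^{n\lambda}$.

(a) As $\theta\searrow0$, the function $(1-u^\theta)/\theta$ increases to $-\ln u$. Hence $\int u^\theta\dd\mu<1-\theta\lambda\le e^{-\theta\lambda}$ for some $\theta$, and $E_t\to1$. The maximizing projections have the stated properties.

(b) By the weak law of large numbers, $\chi=(\varphi^{\otimes n}-t\psi^{\otimes n})_+$ tends to zero in norm. Let $\Phi,\Psi,\Xi$ represent $\varphi^{\otimes n},\psi^{\otimes n},\chi$ in a standard form. Since $\varphi^{\otimes n}\le t\psi^{\otimes n}+\chi$, the map $\sqrt t\,x\Psi\oplus x\Xi\mapsto x\Phi$ is a contraction. So $\Phi=\sqrt t\,y_1\Psi+y_2\Xi$ with contractions $y_1,y_2$ in the commutant, and $\|y_2\Xi\|\to0$. Take for $\varphi_n$ the normalized vector state of $\sqrt t\,y_1\Psi$.
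\end{proof}

\subsection{Local nets and the state at spatial infinity}

The following assumption is in force throughout.

\begin{assumption}\label{ass:net}
Let $s\ge3$. Each double cone $\OO=a+\OO_r$ is assigned a von Neumann algebra $\A(\OO)$ on a Hilbert space $\Hil$. The assignment preserves inclusions, and algebras of spacelike separated double cones commute. There is a continuous unitary representation $U(a)=e^{i(a^0H-\ba\cdot\mathbf P)}$ with $H\ge|\mathbf P|$, such that $\alpha_a=\operatorname{Ad}U(a)$ maps $\A(\OO)$ onto $\A(\OO+a)$.
\end{assumption}

We speak of a \emph{vacuum representation} if moreover $\ker H=\C\Omega$ for a unit vector $\Omega$ that is cyclic for $\bigcup_\OO\A(\OO)$. We then put $\omega=\langle\Omega,\cdot\,\Omega\rangle$. Both sets of conditions pass to the tensor powers $\A(\OO)^{\otimes n}$, $U^{\otimes n}$.

We abbreviate $\A_r=\A(\OO_r)$ and define the average
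\begin{equation}
m_\ell(x)=\frac1{|\OO_\ell|}\int_{\OO_\ell}\alpha_a(x)\dd a .
\end{equation}
A \emph{state of finite energy} is a normal state $\varphi$ on $\mathcal B(\Hil)$ with $\varphi(H)<\infty$. Since $|U(a)-1|^2\le2|a|_1H$, such a state satisfies
\begin{equation}\label{eq:cont}
\|\varphi\circ\alpha_a-\varphi\|\le\sqrt{8|a|_1\varphi(H)} .
\end{equation}
We call $x$ \emph{differentiable} if $a\mapsto\alpha_a(x)$ is continuously differentiable in norm, and we write $\partial_vx$ for its derivative at $0$ in the direction $v$.

The next estimate expresses that local unitaries cannot extract more energy than the state contains. The ideas behind it are those of passivity \cite{puszworonowicz} and of Buchholz's bounds on sums of translated local operators \cite{buchholz}.

\begin{lemma}\label{lem:gradient}
Let $x=x^*\in\A_R$ be differentiable. Suppose that $\|[x,\partial_vx]\|\le\Gamma$ for the null vectors $v=(1,\pm\mathbf e_i)$, $i=1,\dots,s$, where $\Gamma>0$. Then for each $i$ and each state $\varphi$ of finite energy,
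\begin{equation}
\int_{\R^s}\bigl[\varphi(\alpha_\ba\partial_0x)^2+\varphi(\alpha_\ba\partial_ix)^2\bigr]\dd\ba\le2(2R)^s\,\Gamma\,\varphi(H).
\end{equation}
\end{lemma}
\begin{proof}
Fix $v$, let $P_v\ge0$ be the generator of $U(tv)$, and denote $\partial_v$ by a dot. Take $L>2R$ and finitely many points $\ba_j$ of a lattice $\mathbf b+L\mathbb Z^s$. Put $x_j=\alpha_{\ba_j}(x)$ and $A=\sum_jc_jx_j$ with real $c_j$. By locality $[x_j,\dot x_k]=0$ for $j\ne k$, so $\|[A,\dot A]\|\le\Gamma\sum_jc_j^2$.

The unitaries $e^{\pm iA}$ are differentiable and hence preserve the domain of $P_v$. Duhamel's formula gives
\begin{equation}
0\le e^{iA}P_ve^{-iA}=P_v-\int_0^1e^{i\tau A}\dot Ae^{-i\tau A}\dd\tau\le P_v-\dot A+\tfrac12\|[A,\dot A]\| .
\end{equation}
Evaluating in $\varphi$ with $c_j=\varphi(\dot x_j)/\Gamma$, we obtain $\sum_j\varphi(\dot x_j)^2\le2\Gamma\varphi(P_v)$. We extend the sum to the whole lattice, integrate over $\mathbf b\in[0,L)^s$ and let $L\searrow2R$. This gives
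\begin{equation}
\int\varphi(\alpha_\ba\partial_vx)^2\dd\ba\le2(2R)^s\,\Gamma\,\varphi(P_v).
\end{equation}
The claim follows by averaging over $v=(1,\pm\mathbf e_i)$, because the two generators have mean $H$.
\end{proof}

\begin{proposition}\label{prop:infinity}
For every state $\varphi$ of finite energy and every local $x$, the limit
\begin{equation}
\varphi_\infty(x)=\lim_{|\ba|\to\infty}\varphi(\alpha_\ba x)
\end{equation}
exists. The state $\varphi_\infty$ is normal on each $\A_r$ and invariant under spacetime translations, and $(\varphi^{\otimes n})_\infty=\varphi_\infty^{\otimes n}$. In a vacuum representation, $\varphi_\infty=\omega$.
\end{proposition}
\begin{proof}
Let $x=x^*$, and let $x_\epsilon$ be $x$ smeared with a smooth probability density supported in $\OO_\epsilon$. By Lemmas~\ref{lem:gradient} and~\ref{lem:capacity}, the limit exists for $x_\epsilon$. By \eqref{eq:cont}, $\varphi(\alpha_ax_\epsilon)\to\varphi(\alpha_ax)$ uniformly in $a$ as $\epsilon\to0$, so it exists for $x$.

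Preduals are weakly sequentially complete \cite[Cor.~III.5.2]{takesaki}, so $\varphi_\infty$ is normal on $\A_r$. The identity for tensor powers holds on elementary tensors, and then everywhere by normality.

Invariance under space translations is clear. The function $\varphi(\alpha_\ba\partial_0x_\epsilon)$ is square integrable, so its limit $\varphi_\infty(\partial_0x_\epsilon)$ is zero. The same holds for all translates of $x$. Hence $\varphi_\infty(\alpha_ax_\epsilon)$ is independent of $a^0$, and so is $\varphi_\infty(\alpha_ax)$.

Finally, vectors of finite energy are dense, so $\alpha_\ba(x)$ converges weakly to an operator $z$. This operator commutes with $U$ and with all local algebras. In a vacuum representation it follows that $z\Omega=\omega(x)\Omega$, and then that $z=\omega(x)1$.
\end{proof}

For earlier constructions of vacuum states from positive energy representations, see \cite{buchholzwanzenberg,dybalski}.

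\subsection{The logarithm of a smeared test}

\begin{definition}
For $p\in\A_r$ with $0\le p\le1$ and for $\Lambda\ge2$, we define $x_{p,\Lambda}=\ln y\in\A_{3r}$, where
\begin{equation}\label{eq:y}
y=e^{-\Lambda}+\frac1{|\OO_{2r}|}\int_{\OO_{2r}}\bigl(e^{-\Lambda|a|_1/2r}-e^{-\Lambda}\bigr)\,\alpha_a(p)\dd a .
\end{equation}
\end{definition}

The constant in our estimates is
\begin{equation}\label{eq:Cs}
C_s=\frac{2\pi\,3^s\,s^{s+1}}{(s-2)^{s-1}\,|\mathbb S^{s-1}|} .
\end{equation}
One has $C_3=1093.5$, and $C_s\ge4$ for all $s$.

\begin{proposition}\label{prop:log}
The operator $x=x_{p,\Lambda}$ has the following properties.
\begin{enumerate}
\item \emph{(Upper bound)} For every state $\psi$ on $\A_{3r}$,
\[\psi(x)\le\ln\bigl(\psi(m_{2r}p)+e^{-\Lambda}\bigr).\]
\item \emph{(Lower bound)} For every state $\psi$ on $\A_{3r}$ and $0<\delta\le1/\Lambda$,
\[\psi(x)\ge-\Lambda\bigl(1-\psi(m_{2r\delta}\,p)\bigr)-\ln\bigl(5\delta^{-s-1}\bigr).\]
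\item \emph{(Energy bound)} For every state $\varphi$ of finite energy,
\[|\varphi(x)-\varphi_\infty(x)|^s\le C_s\,\Lambda^{s-1}\,r\,\varphi(H).\]
\end{enumerate}
\end{proposition}
\begin{proof}
(a) We have $y\le m_{2r}(p)+e^{-\Lambda}$, and $\psi(\ln y)\le\ln\psi(y)$ by Jensen's inequality.

(b) On $\OO_{2r\delta}$ the kernel in \eqref{eq:y} is at least $e^{-1}-e^{-2}>1/5$. Hence $y\ge e^{-\Lambda}+c\,m_{2r\delta}(p)$ with $c=\delta^{s+1}/5$. The logarithm is operator monotone, and by concavity $\ln(e^{-\Lambda}+cu)\ge-\Lambda(1-u)+\ln c$ for $0\le u\le1$.

(c) Put $\kappa=\Lambda/2r$. Extended by zero, the kernel in \eqref{eq:y} is Lipschitz with compact support, so $y$ and $x$ are differentiable. The derivative of the kernel in the direction $v$ is bounded by $\kappa|v|_1e^{-\kappa|a|_1}$. Since $0\le p\le1$, it follows that
\begin{equation}
\pm\partial_vy\le\frac{\kappa|v|_1}{|\OO_{2r}|}\int_{\OO_{2r}}e^{-\kappa|a|_1}\alpha_a(p)\dd a\le\kappa|v|_1\,y .
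\end{equation}
Lemma~\ref{lem:dlog} now gives $\|\partial_vx\|\le\kappa|v|_1$ and $\|[x,\partial_vx]\|\le\pi\kappa|v|_1$. Therefore $f(\ba)=\varphi(\alpha_\ba x)$ is $\kappa$-Lipschitz, and Lemma~\ref{lem:gradient} applies with $R=3r$ and $\Gamma=2\pi\kappa$. Together with Lemma~\ref{lem:capacity} we get
\begin{equation}
\frac{4(s-2)^{s-1}|\mathbb S^{s-1}|}{s^s\,\kappa^{s-2}}\,|\varphi(x)-\varphi_\infty(x)|^s\le\int|\nabla f|^2\le4\pi s\,(6r)^s\,\kappa\,\varphi(H).
\end{equation}
Inserting $\kappa=\Lambda/2r$ gives the claim.
\end{proof}

\section{Relative entropy and energy}

\subsection{The energy bound}\label{sec:bound}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:net}, every state $\varphi$ of finite energy satisfies
\begin{equation}
S_r(\varphi|\varphi_\infty)\le C_s\,r\,\varphi(H)\qquad\text{for all }r>0 .
\end{equation}
In a vacuum representation, $S_r(\varphi|\omega)\le C_s\,r\,\varphi(H)$ for all normal states $\varphi$ on $\mathcal B(\Hil)$.
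\end{theorem}
\begin{proof}
Let $0<\lambda<S_r(\varphi|\varphi_\infty)$, and let $p_n\in\A_r^{\otimes n}$ be the projections of Lemma~\ref{lem:stein}(a). We apply Prop.~\ref{prop:log} to $x_n=x_{p_n,n\lambda}$ in the $n$-th tensor power of the net, in which $\varphi^{\otimes n}$ has energy $n\varphi(H)$.

The state $\varphi_\infty^{\otimes n}$ is locally normal and translation invariant, so part (a) gives
\[\varphi_\infty^{\otimes n}(x_n)\le\ln2-n\lambda .\]
Next take $\delta=n^{-2}$. By \eqref{eq:cont}, $\varphi^{\otimes n}(m_{2r\delta}\,p_n)\ge\varphi^{\otimes n}(p_n)-4\sqrt{r\varphi(H)/n}$, which tends to $1$. So part (b) gives $\varphi^{\otimes n}(x_n)\ge-o(n)$. By part (c),
\[\bigl(n\lambda-o(n)\bigr)^s\le C_s\,(n\lambda)^{s-1}\,r\,n\,\varphi(H).\]
Dividing by $n^s$ and letting $n\to\infty$, we find $\lambda\le C_sr\varphi(H)$. The second statement follows from Prop.~\ref{prop:infinity}, and is trivial for infinite energy.
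\end{proof}

In particular $\varphi\ll\varphi_\infty$ on each local algebra. So in any positive energy representation, each state of finite energy is locally normal with respect to a translation invariant state.

\begin{example}
The condition $s\ge3$ cannot be dropped. Consider the massless free scalar field with $s=2$, and the coherent states with Cauchy data $(u,0)$, where $u\in C_c^\infty(\R^2)$ equals $1$ on the unit disc. They all have the same restriction to $\A_1$, which differs from $\omega$. Their energies $\frac12\int|\nabla u|^2$ have infimum zero.
\end{example}

From here until the end of Sec.~\ref{sec:split} we work in a vacuum representation. The first part of the next corollary has the form of the semiboundedness estimate that Gross showed to be equivalent to a logarithmic Sobolev inequality \cite{gross}. In the second part, $\varphi$ and $\omega$ exchange roles.

\begin{corollary}\label{cor:tests}
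\leavevmode
\begin{enumerate}
\item For $h=h^*\in\A_r$ one has $h\le C_srH+\ln\omega(e^h)$. In particular, if $p\in\A_r$ is a projection with $\omega(p)\le e^{-\Lambda}$, then $\Lambda p\le C_srH+\ln2$.
\item There is a constant $C_s'$, depending only on $s$, with the following property. For each projection $p\in\A_r$ with $\omega(p)\ge3/4$ and each state $\varphi$ of finite energy,
\[\varphi(m_{2r}p)\ge\exp\bigl(-C_s'\,(1+r\varphi(H))\bigr).\]
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Restrict the states to the abelian algebra generated by $h$. Monotonicity of relative entropy and the classical Gibbs inequality give $\varphi(h)\le S_r(\varphi|\omega)+\ln\omega(e^h)$. Now use Thm.~\ref{thm:main}.

(b) Suppose $\varphi(m_{2r}p)\le e^{-\Lambda}$ with $\Lambda\ge2$. By Prop.~\ref{prop:log}(a) and (b) with $\delta=1/\Lambda$,
\[\omega(x_{p,\Lambda})-\varphi(x_{p,\Lambda})\ge\tfrac34\Lambda-\ln(10\Lambda^{s+1}).\]
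This is at least $\Lambda/2$ once $\Lambda$ exceeds a constant $\Lambda_s$. In that case Prop.~\ref{prop:log}(c) gives $\Lambda\le2^sC_sr\varphi(H)$.
\end{proof}

\subsection{Decay of hockeystick divergences}\label{sec:decay}

A local operator that annihilates $\Omega$ is zero. We now make this quantitative. The analytic continuation in the proof is a quantitative form of an argument of Borchers \cite{borchers}.

\begin{theorem}\label{thm:separating}
Let $\gamma=1/(2C_s)$. There is a numerical constant $C$ such that
\begin{equation}\label{eq:sep}
\|xe^{-rH}\|\le C\,\|x\Omega\|^\gamma\,\|x\|^{1-\gamma}\qquad\text{for all }x\in\A_r .
\end{equation}
Consequently, for every normal state $\varphi$ on $\mathcal B(\Hil)$, the hockeystick divergences on $\A_r$ satisfy
\begin{equation}
E_t(\varphi|\omega)\le C^2\,\varphi(e^{2rH})\,t^{-\gamma}.
\end{equation}
\end{theorem}
\begin{proof}
Choose units with $r=1$. Let $\|x\|\le1$ and $\|x\Omega\|^2\le e^{-\Lambda}$ with $\Lambda\ge0$. Define the elements
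\[h=\frac12\int_{-1}^1e^{-itH}x^*x\,e^{itH}\dd t,\qquad p=\mathbf 1[h>e^{-\Lambda/2}]\]
of $\A_2$. Then $\omega(p)\le e^{-\Lambda/2}$, and Cor.~\ref{cor:tests}(a) gives $\frac\Lambda2p\le2C_sH+\ln2$. Therefore
\begin{equation}\label{eq:gap}
H':=H+\Lambda(1-p)\ge\frac\Lambda{4C_s}-1 .
\end{equation}

For a unit vector $\xi$, the function $G(z)=xe^{izH}(1-p)\xi$ is holomorphic and bounded by $1$ in the upper half-plane, and $\int_{-1}^1\|G(t)\|^2\dd t\le2e^{-\Lambda/2}$. For $0<\tau\le1$, the Poisson kernel at $i\tau$ is at most $1/(\pi\tau)$ and gives mass at least $1/2$ to $[-1,1]$. Subharmonicity of $\ln\|G\|$ and Jensen's inequality yield
\[\|G(i\tau)\|^2\le\Bigl(\frac4{\pi\tau}\,e^{-\Lambda/2}\Bigr)^{1/2}.\]
Thus $\|xe^{-\tau H}(1-p)\|\le(2/\tau)^{1/4}e^{-\Lambda/8}$. We insert this and \eqref{eq:gap} into Duhamel's formula
\[xe^{-H}=xe^{-H'}+\Lambda\int_0^1xe^{-\tau H}(1-p)\,e^{-(1-\tau)H'}\dd\tau .\]
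Since $H'\ge0$ and $C_s\ge4$, we obtain
\[\|xe^{-H}\|\le e^{1-\Lambda/4C_s}+2\Lambda e^{-\Lambda/8}\le Ce^{-\Lambda/4C_s},\]
which is \eqref{eq:sep}.

A projection $p$ that attains $E_t(\varphi|\omega)$ has $\omega(p)\le1/t$. The second claim follows from $E_t(\varphi|\omega)\le\varphi(p)\le\varphi(e^{2rH})\|pe^{-rH}\|^2$.
\end{proof}

In particular $\omega$ is faithful on each $\A_r$. Moreover, if $\varphi(e^{2rH})<\infty$, then the $f$-divergence of \cite{cfls} on $\A_r$ is finite for $f(t)=t^{1+\epsilon}$ with $0<\epsilon<\gamma$.

\subsection{The converse bound}\label{sec:converse}

\begin{definition}
The \emph{preparation energy} of a normal state $\varphi$ on $\A_r$ is
\[W_r(\varphi)=\lim_{\epsilon\searrow0}\,\inf\bigl\{\psi(H):\psi\text{ a normal state on }\mathcal B(\Hil),\ \|\psi|_{\A_r}-\varphi\|\le\epsilon\bigr\}.\]
\end{definition}

This is the lower semicontinuous hull of a nonnegative convex function on the predual. It is therefore the supremum of its continuous affine minorants:
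\begin{equation}\label{eq:dual}
W_r(\varphi)=\sup\{\varphi(h):h=h^*\in\A_r,\ h\le H\}.
\end{equation}

\begin{theorem}\label{thm:converse}
Let $r<R$ and let $\varphi$ be a normal state on $\A_R$. Then both inequalities in \eqref{eq:introtwo} hold. In particular,
\begin{equation}
S_r(\varphi|\omega)\le\frac{C_s}\pi\,\frac r{R-r}\,S_R(\varphi|\omega).
\end{equation}
\end{theorem}
\begin{proof}
The first inequality in \eqref{eq:introtwo} follows from Thm.~\ref{thm:main} and the lower semicontinuity of relative entropy. For the second, put $T=R-r$ and take $h$ as in \eqref{eq:dual}.

Suppose first that $\varphi\le t\omega$ on $\A_R$. Then $\varphi$ is the vector state of $y\Omega$ for some $y\in\A_R'$ with $\|y\|\le\sqrt t$. Since $H-h\ge0$, the function
\[F(z)=\langle y^*y\Omega,e^{iz(H-h)}\Omega\rangle\]
is holomorphic and bounded by $\sqrt t$ in the upper half-plane. For real $|u|\le T$, the Dyson series shows that the unitary $V(u)=e^{iu(H-h)}e^{-iuH}$ lies in $\A_R$. Hence $|F(u)|=|\varphi(V(u))|\le1$ for these $u$. The two-constants theorem gives
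\[\ln|F(i\tau)|\le\frac1\pi\arctan(\tau/T)\,\ln t .\]
As $\Omega$ is in the domain of $H-h$, we have $F(i\tau)=1+\tau\varphi(h)+o(\tau)$. Therefore
\begin{equation}\label{eq:dmax}
\varphi(h)\le\frac{\ln t}{\pi T}.
\end{equation}

In general, let $\lambda>S_R(\varphi|\omega)$ and take $\varphi_n$ from Lemma~\ref{lem:stein}(b). The sum $h_n$ of the $n$ copies of $h$ is bounded above by the Hamiltonian of the $n$-th tensor power. By \eqref{eq:dmax},
\[n\varphi(h)\le\varphi_n(h_n)+n\|h\|\,\|\varphi_n-\varphi^{\otimes n}\|\le\frac{n\lambda+\ln2}{\pi T}+o(n).\]
So $\varphi(h)\le\lambda/(\pi T)$, as required.
\end{proof}

\begin{example}
For the massless free scalar field with $s=3$, take a coherent state with Cauchy data $(0,g)$ supported in the ball of radius $r$. Its energy is $\frac12\int g^2$, and $S_R=\frac\pi{2R}\int(R^2-|\ba|^2)g^2$ for $R\ge r$ \cite{longomorsella}. If $g$ is concentrated near the origin, $S_R$ is close to $\pi R\,\varphi(H)$. Hence the factor $r$ in Thm.~\ref{thm:main} and the rate $r/R$ in Thm.~\ref{thm:converse} cannot be improved.
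\end{example}

\section{The split property and nuclearity}\label{sec:split}

An inclusion $\M\subset\N$ is \emph{quasi-split} if $x\otimes y\mapsto xy$ extends to a normal representation of $\M\otimes\N'$. This holds if the inclusion is \emph{split}, that is, if there is a type I factor between $\M$ and $\N$. The map \eqref{eq:Theta} is \emph{nuclear} if it has the form $x\mapsto\sum_n\ell_n(x)\xi_n$ with $\sum_n\|\ell_n\|\|\xi_n\|<\infty$.

Let $\K_r$ be the closure of $\{x\Omega:x=x^*\in\A_r\}$. It is a real Hilbert space with scalar product $\operatorname{Re}\langle\cdot,\cdot\rangle$. The singular values of $e^{-\beta H}|_{\K_r}$ are
\begin{equation}
b_d(r,\beta)=\sup_{\dim V=d}\ \min_{\xi\in V,\,\|\xi\|=1}\|e^{-\beta H}\xi\|=\inf_{\operatorname{codim}V<d}\|e^{-\beta H}|_V\|,
\end{equation}
where $V$ runs over real subspaces of $\K_r$. Their rate of decay is
\begin{equation}
\nu(r,\beta)=\liminf_{d\to\infty}\frac{-\ln b_d(r,\beta)}{\ln d}.
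\end{equation}

\subsection{Power law decay}

The next lemma is a monogamy statement. If a large family of vectors can be created from $\Omega$ by each of three commuting algebras, then their mixture is far from the product state.

\begin{lemma}\label{lem:monogamy}
Let $\M_1,\M_2,\M_3$ be commuting von Neumann algebras on $\Hil$ such that multiplication extends to a normal representation $\pi$ of $\N=\M_1\otimes\M_2\otimes\M_3$. Let $\sigma$ be the product of the states $\omega|_{\M_l}$. Let $\Phi\in\C^D\otimes\Hil$ with $\|\Phi\|\le1$, and let $X_l$ be columns with $D$ entries from $\M_l$ such that
\[\|X_l\Omega-\Phi\|\le\epsilon,\qquad\|(\mathrm{id}\otimes\omega)(X_lX_l^*)\|\le g,\qquad l=1,2,3 .\]
Then there is a projection $p\in\N$ with $\|(1\otimes\pi(p))\Phi\|\le7\epsilon$ and $\sigma(1-p)\le D^2g^3\epsilon^{-8}$.
\end{lemma}
\begin{proof}
We let $M_D(\N)$ act on $\C^D\otimes\Hil$ through $\pi$. Put $T_l=\mathbf 1[X_lX_l^*>\epsilon^2]\in M_D(\M_l)$. Then $\|(1-T_l)X_l\|\le\epsilon$, so $\|(1-T_l)\Phi\|\le2\epsilon$. Hence $G=T_1T_2T_3$ satisfies $\|\Phi-G\Phi\|\le6\epsilon$.

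We also have $(\mathrm{id}\otimes\omega)(T_l)\le g\epsilon^{-2}$. Applying $\omega$ to the third, second and first factor of $GG^*=T_1T_2T_3T_2T_1$ in turn, we get $(\mathrm{id}\otimes\sigma)(GG^*)\le g^3\epsilon^{-6}$. So the sum $Z\in\N$ of the diagonal entries of $GG^*$ has $\sigma(Z)\le Dg^3\epsilon^{-6}$.

Define $p$ by $1-p=\mathbf 1[Z>\epsilon^2/D]$. Markov's inequality gives the bound on $\sigma(1-p)$. A positive $D\times D$ operator matrix is at most $D$ times its diagonal part, so $GG^*\le D\,(1\otimes Z)$. Therefore $\|(1\otimes p)G\|\le\epsilon$, and $\|(1\otimes\pi(p))\Phi\|\le7\epsilon$.
\end{proof}

\begin{proposition}\label{prop:power}
For each $K\ge1$ there is $\nu_0>0$, depending only on $K$ and $s$, such that either of the following conditions implies $\nu(r,r)>\nu_0$:
\begin{enumerate}
\item The inclusion $\A_{2r}\subset\A_{2Kr}$ is quasi-split.
\item The map $\Theta_{Kr,r}$ is nuclear.
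\end{enumerate}
\end{proposition}
\begin{proof}
Choose units with $r=1$.

(a) In this part, $C$ denotes constants that depend only on $K$ and $s$. Put $\mathbf c_l=5K(l-2)\mathbf e_1$ and $\M_l=\A(\mathbf c_l+\OO_2)\subset\A_{7K}$ for $l=1,2,3$. Using the hypothesis twice, we obtain the normal representation $\pi$ of Lemma~\ref{lem:monogamy}. The state $\sigma$ is faithful, so $E_t(\omega\circ\pi|\sigma)\to0$ as $t\to\infty$ \cite[Sec.~2.2]{cfls}. Fix $t$ with $E_t(\omega\circ\pi|\sigma)\le1/8$.

Let $0<\eta<b_d(1,1)$. There are selfadjoint $x_1,\dots,x_d\in\A_1$ such that the vectors $\xi_i=x_i\Omega$ are orthonormal in $\K_1$ and $\|e^{-H}\xi_i\|\ge\eta$. Separating real and imaginary parts, we see that
\begin{equation}\label{eq:bessel}
\Bigl\|\sum_iz_i\xi_i\Bigr\|^2\le2\sum_i|z_i|^2\qquad\text{for }z\in\C^d .
\end{equation}
Let $\rho$ be the mean of the vector functionals of the $e^{-H}\xi_i$. Then $\rho(1)\ge\eta^2$ and $\rho(e^{2H})=1$. By Jensen's inequality the state $\rho/\rho(1)$ has energy at most $\ln(1/\eta)$. So Cor.~\ref{cor:tests}(b) gives
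\begin{equation}\label{eq:lower}
\rho(m_{14K}\,q)\ge e^{-C}\eta^C\qquad\text{for all projections }q\in\A_{7K}\text{ with }\omega(q)\ge\tfrac34 .
\end{equation}
We will construct such a $q$ for which the left side is a negative power of $d$.

Let $0<\epsilon\le1/2$. Partition $\OO_{14K}$ into $N\le C\epsilon^{-s-1}$ cells of $|\cdot|_1$-diameter at most $\epsilon$. Let $w_j$ be their relative volumes, and choose a point $a_j$ in each. Put $D=dN$ and
\[\Phi=\bigl(\sqrt{w_j/d}\;U(-a_j)e^{-H}\xi_i\bigr)_{i,j}\in\C^D\otimes\Hil .\]
Since $\|(U(a)-U(a'))e^{-H}\|\le|a-a'|_1$, every projection $q$ satisfies
\begin{equation}\label{eq:discrete}
\rho(m_{14K}\,q)\le\|(1\otimes q)\Phi\|^2+2\epsilon .
\end{equation}

We apply Lemma~\ref{lem:translate} with $L=19K$ to the points $-a_j-\mathbf c_l$, and shift the resulting measures by $\mathbf c_l$. This gives measures $\mu_{jl}$ on $\mathbf c_l+\overline{\OO_1}$ with $\|\mu_{jl}\|\le\epsilon^{-k}$ and $\|\int U\dd\mu_{jl}-U(-a_j)e^{-H}\|\le\epsilon$. Define the columns
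\[X_l=\Bigl(\sqrt{w_j/d}\int\alpha_a(x_i)\dd\mu_{jl}(a)\Bigr)_{i,j}.\]
Their entries lie in $\M_l$, and $\|X_l\Omega-\Phi\|\le\epsilon$. Because the $x_i$ are selfadjoint, \eqref{eq:bessel} gives for $z\in\C^D$
\[\|X_l^*(z\otimes\Omega)\|\le\epsilon^{-k}\sum_j\sqrt{w_j/d}\,\Bigl\|\sum_iz_{ij}\xi_i\Bigr\|\le\epsilon^{-k}\sqrt{2/d}\,\|z\| .\]
So Lemma~\ref{lem:monogamy} applies with $g=2\epsilon^{-2k}/d$. It yields a projection $p$ with
\[\sigma(1-p)\le Cd^{-1}\epsilon^{-k'},\qquad k'=2s+6k+10 .\]

Now take $d$ large, $\epsilon=d^{-1/2k'}$ and $q=\pi(p)$. Then $\omega(1-q)\le\frac18+tCd^{-1/2}\le\frac14$. By \eqref{eq:lower} and \eqref{eq:discrete},
\[e^{-C}\eta^C\le49\epsilon^2+2\epsilon\le51\,d^{-1/2k'} .\]
Hence $\nu(1,1)\ge1/(2k'C)$. The number $t$ affects only how large $d$ has to be.

(b) Here $C$ may depend on the net. A nuclear map into a Hilbert space factors through a Hilbert--Schmidt operator on $\ell^2$. So $\Theta_{K,1}$ maps the unit ball to within $Cd^{-1/2}$ of a subspace of complex dimension $d$.

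Let $x=x^*\in\A_1$ with $\|x\Omega\|\le1$, and put $p=\mathbf 1[\,|x|>d^{1/4}]$. Then $\|(1-p)x\|\le d^{1/4}$ and $\|p\Omega\|\le d^{-1/4}$. By Thm.~\ref{thm:separating},
\[\|e^{-KH}px\Omega\|\le\|pe^{-H}\|\le Cd^{-\gamma/4}.\]
Hence $e^{-KH}x\Omega$ is within $Cd^{-\gamma/4}$ of that subspace, and $b_{2d+1}(1,K)\le Cd^{-\gamma/4}$. For unit vectors $\|e^{-H}\xi\|\le\|e^{-KH}\xi\|^{1/K}$, so $\nu(1,1)\ge\gamma/4K$.
\end{proof}

\subsection{Equivalence of the two properties}

A fixed positive rate of decay improves as the temperature is lowered.

\begin{lemma}\label{lem:iterate}
Suppose that $\nu(r,r)>\nu_0>0$ for all $r>r_0$. Then $\nu\bigl(r,(2^j-1)r\bigr)\ge j\nu_0/5$ for all $r>r_0$ and all integers $j\ge1$.
\end{lemma}
\begin{proof}
For large $d$, let $N=\lfloor\frac{\nu_0}3\ln d\rfloor$ and
\[g(E)=\Bigl(\frac{\sin(rE/N)}{rE/N}\Bigr)^N .\]
This is the Fourier transform of a probability measure on $[-r,r]$, so $g(H)\K_r\subset\K_{2r}$. Moreover $|g(E)|\le2^{-N}$ for $rE\ge2N$, and $g(E)\ge e^{-rE}$ for $0\le rE\le N$. For $\beta>r$ and unit vectors $\xi$ it follows that
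\begin{align*}
\|g(H)\xi\|&\le e^{2N}\|e^{-rH}\xi\|+2^{-N},\\
\|e^{-\beta H}\xi\|&\le\|e^{-(\beta-r)H}g(H)\xi\|+e^{-\beta N/r}.
\end{align*}
By hypothesis, $e^{-rH}$ has norm at most $d^{-\nu_0}\le e^{-3N}$ on a subspace of $\K_r$ of codimension less than $d$. On this subspace $g(H)$ has norm at most $2^{1-N}$. We intersect it with the preimage under $g(H)$ of a subspace of $\K_{2r}$ of codimension less than $d$, and obtain
\[b_{2d}(r,\beta)\le2^{1-N}\,b_d(2r,\beta-r)+e^{-\beta N/r}.\]
Since $\frac13\ln2>\frac15$, this means
\[\nu(r,\beta)\ge\min\Bigl(\frac{\nu_0}5+\nu(2r,\beta-r),\ \frac{\nu_0\beta}{3r}\Bigr).\]
For $\beta=(2^{j+1}-1)r$ we have $\beta-r=(2^j-1)\,2r$, so the claim follows by induction on $j$.
\end{proof}

\begin{theorem}\label{thm:split}
Consider a vacuum representation with $s\ge3$, and let $r_0\ge0$. The following are equivalent.
\begin{enumerate}
\item \emph{(Split property)} For some $K\ge1$, the inclusion $\A_r\subset\A_{Kr}$ is quasi-split for all $r>r_0$.
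\item \emph{(Nuclearity)} For some $K\ge1$, the map $\Theta_{Kr,r}$ is nuclear for all $r>r_0$.
\item \emph{(Schatten classes)} For each $q>0$ there is $K_q$ such that $\sum_db_d(r,\beta)^q<\infty$ for all $r>r_0$ and $\beta\ge K_qr$.
\end{enumerate}
In particular, there is a constant $K(s)$ with the following property. If $\A_r\subset\A_R$ is split for all $r<R$, then $\Theta_{\beta,r}$ is nuclear whenever $\beta\ge K(s)\,r$.
\end{theorem}
\begin{proof}
By Prop.~\ref{prop:power} and Lemma~\ref{lem:iterate}, each of (a) and (b) implies (c), with $K_q$ depending only on $q$, $K$ and $s$.

Assume (c), and let $\beta\ge K_qr$. Choose an orthonormal basis $(e_n)$ of $\K_r$ with $\|e^{-\beta H}e_n\|=b_n(r,\beta)$. The normal functionals $\ell_n(x)=\frac12(\langle e_n,x\Omega\rangle+\langle\Omega,xe_n\rangle)$ have norm at most $1$, and $x\Omega=\sum_n\ell_n(x)e_n$ for $x\in\A_r$. With $q=1$ this shows that $\Theta_{\beta,r}$ is nuclear. This proves (b), and also the last statement.

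For (a) we use the analyticity argument of \cite{bdf,bdl}. Let $y\in\A_{r+\beta}'$ with $\|y\|\le1$, and let $\xi\in\K_r$ be a unit vector. The functions $\langle y^*\Omega,e^{izH}\xi\rangle$ for $\operatorname{Im}z\ge0$ and $\langle\xi,e^{-izH}y\Omega\rangle$ for $\operatorname{Im}z\le0$ agree on $(-\beta,\beta)$. So they define a holomorphic function on the strip $|\operatorname{Im}z|<\beta$, slit along the real half-lines $|z|\ge\beta$. It is bounded by $1$, and by $\|e^{-\beta H}\xi\|$ on the two edges of the strip. The two-constants theorem gives
\[|\langle y^*\Omega,\xi\rangle|\le\|e^{-\beta H}\xi\|^\theta\]
with a numerical constant $\theta>0$. Take $q=\theta$ and $\beta=K_\theta r$. Then the series
\[\omega(yx)=\sum_n\ell_n(x)\,\langle y^*\Omega,e_n\rangle\]
converges absolutely in the predual of $\A_r\otimes\A_{r+\beta}'$, and defines a normal state. The vector $\Omega$ is separating for $\A_{r+\beta}$, hence cyclic for its commutant. So the GNS representation of this state is $x\otimes y\mapsto xy$, and it is normal. This proves (a) with $K=1+K_\theta$.
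\end{proof}

\section{Analytic lemmas}\label{sec:lemmas}

We finally prove the three lemmas used above. They do not depend on the preceding results.

\begin{lemma}\label{lem:dlog}
Let $u\mapsto y(u)$ be a norm differentiable family of positive invertible operators. Suppose that $-ky\le\dot y\le ky$ at some point. Then at this point $x=\ln y$ satisfies $\|\dot x\|\le k$ and $\|[x,\dot x]\|\le\pi k$.
\end{lemma}
\begin{proof}
Put $B=y^{-1/2}\dot y\,y^{-1/2}$, so that $\|B\|\le k$. Let $w(t)=\pi/(2\cosh^2\pi t)$, whose Fourier transform is $v/(2\sinh(v/2))$. Then
\begin{equation}\label{eq:dlog}
\dot x=\int_0^\infty(y+t)^{-1}\dot y\,(y+t)^{-1}\dd t=\int_\R w(t)\,e^{itx}Be^{-itx}\dd t .
\end{equation}
The second equality is an identity from \cite{sbt}. If $y$ has finite spectrum, both sides multiply the block of $\dot y$ between eigenvalues $\lambda$ and $\lambda'$ by the divided difference $(\ln\lambda-\ln\lambda')/(\lambda-\lambda')$. The general case follows by norm continuity in $y$.

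Since $\int w=1$, we have $\|\dot x\|\le k$. An integration by parts in \eqref{eq:dlog} gives
\[i[x,\dot x]=-\int_\R w'(t)\,e^{itx}Be^{-itx}\dd t,\]
and $\int|w'|=2w(0)=\pi$.
\end{proof}

\begin{lemma}\label{lem:capacity}
Let $s\ge3$, and let $f\in C^1(\R^s)$ be real with $|\nabla f|\le\kappa$ and $\nabla f\in L^2$. Then $f$ has a limit $f_\infty$ at infinity, and
\[\int|\nabla f|^2\ge\frac{4(s-2)^{s-1}|\mathbb S^{s-1}|}{s^s\,\kappa^{s-2}}\,|f(0)-f_\infty|^s .\]
\end{lemma}
\begin{proof}
By Sobolev's theorem \cite[Thm.~4.5.9]{hormander}, $f-f_\infty\in L^{2s/(s-2)}$ for some constant $f_\infty$. As $f$ is uniformly continuous, it tends to $f_\infty$.

Suppose $D=|f(0)-f_\infty|>0$. On the sphere of radius $\varrho=(s-2)D/(s\kappa)$ we have $|f-f_\infty|\ge2D/s$. For each unit vector $\mathbf e$, the Cauchy--Schwarz inequality gives
\[\Bigl(\frac{2D}s\Bigr)^2\le\frac{\varrho^{2-s}}{s-2}\int_\varrho^\infty|\nabla f(t\mathbf e)|^2\,t^{s-1}\dd t .\]
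Integration over $\mathbf e$ proves the claim.
\end{proof}

\begin{lemma}\label{lem:translate}
For each $L>0$ there is $k>0$, depending only on $L$, with the following property. For $|a|_1\le L$ and $0<\epsilon\le1/2$, there is a complex measure $\mu$ on $\overline{\OO_1}$ such that
\[\|\mu\|\le\epsilon^{-k},\qquad\Bigl\|\int U\dd\mu-U(a)e^{-H}\Bigr\|\le\epsilon .\]
\end{lemma}
\begin{proof}
Write $\ba=|\ba|\mathbf e$ with a unit vector $\mathbf e$. Let $P_\pm\ge0$ generate the translations along $v_\pm=(1,\pm\mathbf e)$. Then
\[U(a)e^{-H}=e^{iz_+P_+}e^{iz_-P_-},\qquad z_\pm=\tfrac12(a^0\pm|\ba|+i).\]
In the upper half-plane, the interval $I=[-\frac14,\frac14]$ has harmonic measure at least $\theta=\theta(L)>0$ at the points $z=z_\pm$. Let $F(\zeta)=\sum_jc_je^{i\zeta E_j}$ be a finite sum with distinct $E_j\ge0$, and put $\delta=\epsilon/3$. By the two-constants theorem,
\[|F(z)|\le\|c\|_1^{1-\theta}\,\sup_I|F|^\theta\le\delta\,\|c\|_1+\delta^{-1/\theta}\sup_I|F| .\]
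By the Hahn--Banach theorem, the functional $F\mapsto F(z)$ is a sum of two functionals, each bounded by one of the two terms on the right. The second is given by a measure $\mu_\pm$ on $I$ with $\|\mu_\pm\|\le\delta^{-1/\theta}$. Evaluating on a single exponential, we get
\[\Bigl|e^{iz_\pm E}-\int_Ie^{itE}\dd\mu_\pm(t)\Bigr|\le\delta\qquad\text{for all }E\ge0 .\]
Let $\mu$ be the image of $\mu_+\otimes\mu_-$ under $(t_+,t_-)\mapsto t_+v_++t_-v_-$. It is supported in $\overline{\OO_1}$, and the error is at most $2\delta+\delta^2\le\epsilon$. Its norm is at most $(3/\epsilon)^{2/\theta}\le\epsilon^{-6/\theta}$.
\end{proof}

\end{document}
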